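\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}

\newcommand{\p}{\partial}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Linear instability of fat black rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
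\keywords{black rings, linear instability, Einstein equations, canonical energy}

\begin{abstract}
We consider the black rings of Emparan and Reall, which solve the vacuum Einstein equations in $1+4$ dimensions and are parametrized, up to scale, by a thickness $\nu\in(0,1)$. We prove that every ring on the fat branch $1/2<\nu<1$ has an exponentially growing mode. The mode preserves both rotational symmetries, is smooth at the future event horizon and decays at spatial infinity. This confirms the radial instability predicted by Arcioni and Lozano-Tellechea and by Elvang, Emparan and Virmani, in the whole predicted range. No numerical computation is used.
\end{abstract}

\maketitle

\section{Introduction and statements of main results}

A stationary solution of a Hamiltonian system is expected to be unstable if its energy can be lowered while the other conserved quantities are kept fixed. A proof requires two things. One has to find a direction in which the energy decreases, and one has to show that this direction forces the linearized equation to have a growing solution. For black holes, both tasks are complicated by the constraint equations and by the horizon.

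The black rings of Emparan and Reall \cite{ER1} are stationary, asymptotically flat vacuum black holes with horizon $S^1\times S^2$. They form a \emph{thin} branch and a \emph{fat} branch, which meet at the ring of least angular momentum for a given mass. Arcioni and Lozano-Tellechea \cite{AL} inferred from this turning point that fat rings should be unstable. Elvang, Emparan and Virmani \cite{EEV} studied the forces in rings with a conical singularity and predicted that all fat rings are unstable under changes of radius. Figueras, Murata and Reall \cite{FMR} found, numerically, initial data near fat rings which violate a local Penrose inequality, and they asked whether such a violation implies exponential growth. The instability was later seen in simulations \cite{FKT}.

Less has been proved. Benomio \cite{Be} showed that scalar waves on a class of rings obey no uniform decay rate faster than logarithmic. Hollands and Wald \cite{HW} showed that a perturbation with negative canonical energy and vanishing charges cannot settle down to a stationary one, and Schiffrin and Wald \cite{ScW} obtained such perturbations close to a turning point. The work closest to ours is that of Prabhu and Wald \cite{PW}, who proved exponential growth provided that the perturbation of negative energy is the \emph{time derivative} of another perturbation. Collingbourne \cite{Col} constructed growing modes for the Schwarzschild black string and listed black rings among the remaining problems. To our knowledge, no growing solution has been proved to exist for any fat ring.

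Part of our argument resembles an idea of Hakkaev, Stanislavova and Stefanov \cite{HSS}. They reduce the transverse instability of periodic waves in KP-I to the inequality $\langle \cL u',u'\rangle<0$, where $\cL$ is the Hessian of the energy. They satisfy it with a combination of explicit functions, whose coefficients are chosen so that it has mean zero and is therefore a derivative. Here the explicit functions come from the three parameters of the conically singular rings, and the mean-zero conditions say that the area and the angular momentum do not change. Two further steps are needed. We remove the conical singularity by an explicit harmonic conformal factor, and we show that the resulting perturbation can be replaced by a time derivative of almost the same energy.

We use the following notion of instability.

\begin{definition}
Let $g$ be a stationary vacuum black hole with stationary Killing field $T$. A \emph{growing mode} is a solution $h$ of $\Ric'_g(h)=0$ on the exterior, with $\cL_Th=\si h$ for some $\si>0$, such that
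\begin{enumerate}
\item $h$ is smooth up to and including the future event horizon;
\item $h$ and all its derivatives decay exponentially at spatial infinity;
\item $h$ is not \emph{pure gauge}, that is, $h\ne\cL_\xi g$ for every smooth vector field $\xi$ on the exterior.
\end{enumerate}
\end{definition}

\subsection{Black rings}\label{sec:rings}
The facts in this subsection are standard, see \cite{ER2,EEV,CC}. Let $R>0$ and $0<\nu<\la<1$, and put
$$
F(x)=1+\la x,\qquad G(x)=(1-x^2)(1+\nu x),
$$
$$
L=\frac{R^2(1-\la)}{(1-\nu)^2},\qquad c_0^2=L\la(\la-\nu)\frac{1+\la}{1-\la}.
$$
For $-1\le x\le1$, $-1/\nu<y\le-1$ and $2\pi$-periodic angles $\psi,\phi$, the metric
\begin{equation}\label{ring}
\begin{split}
g={}&-\frac{F(y)}{F(x)}\Big(dt-c_0\frac{1+y}{F(y)}d\psi\Big)^2\\
&+\frac{F(x)}{(x-y)^2}\Big[R^2\Big(\frac{dx^2}{G(x)}-\frac{dy^2}{G(y)}\Big)
+L\Big(\frac{G(x)}{F(x)}d\phi^2-\frac{G(y)}{F(y)}d\psi^2\Big)\Big]
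\end{split}
\end{equation}
is Ricci flat. Spatial infinity is the corner $x=y=-1$. The \emph{axes} are the sets $\{x=-1\}$, $\{y=-1\}$ and the disc $D=\{x=1\}$. The last two meet at the centre $o$ of the ring. The cone angle around $D$ is $2\pi e^b$, where
\begin{equation}\label{b}
e^{2b}=\frac{(1-\la)(1+\nu)^2}{(1+\la)(1-\nu)^2},
\end{equation}
and the other two axes are regular. The ring is \emph{balanced} if $b=0$, that is $\la=2\nu/(1+\nu^2)$. A balanced ring is \emph{fat} if $\nu>1/2$ and \emph{thin} if $\nu<1/2$.

Write
$$
g=-N^2dt^2+X_1(d\psi-\Omega\,dt)^2+X_2\,d\phi^2+\ga_2,
$$
where $\ga_2$ is the $(x,y)$ part. The exterior of a balanced ring is $\mathbb R\times\Sigma$, and it is globally hyperbolic with Cauchy surface $\Sigma=\{t=0\}$. The induced metric is $\ga=\ga_2+X_1d\psi^2+X_2d\phi^2$. The closure $\overline\Sigma$ has as its boundary the bifurcation surface $B=\{y=-1/\nu\}$. The pairs $(\sqrt{1\pm x},\phi)$ and $(\sqrt{-1-y},\psi)$ are polar coordinates at the axes. If $\mu=y+1/\nu$, then $\sqrt\mu$ is a normal coordinate at $B$, and $\ga$ extends smoothly by reflection in $B$. We denote by $\Sigma^\circ$ the complement of the axes in $\Sigma$, and by $\tau$ the distance to $B$. Then $N=\varkappa\tau+O(\tau^3)$ with a constant $\varkappa>0$. The function $\Omega$ is smooth in $(x,y)$ and equals a constant $\Omega_H$ on $B$.

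Near infinity we use Cartesian coordinates on $\mathbb R^2\times\mathbb R^2$ with angles $\psi,\phi$ and radii
$$
r_1=\frac{\sqrt{L(1-\nu)(y^2-1)}}{x-y},\qquad r_2=\frac{\sqrt{L(1-\nu)(1-x^2)}}{x-y}.
$$
Let $r$ be a smooth positive function on $\overline\Sigma$ equal to $(r_1^2+r_2^2)^{1/2}$ there. Then $\ga_{ij}-\delta_{ij}$ and $N-1$ are $O(r^{-2})$, and $\Omega=O(r^{-4})$. Each derivative gains a factor $r^{-1}$.

Finally, $N^2\ga^{yy}=4\varkappa^2\mu^2(1+O(\mu))$. Choose $\mathfrak f(y)$ vanishing outside a collar of $B$, with $0\le\mathfrak f'<(N^2\ga^{yy})^{-1/2}$, and with $\mathfrak f'=(2\varkappa\mu)^{-1}-C$ for small $\mu$, where $C$ is large. In the coordinates
\begin{equation}\label{tstar}
t_*=t+\mathfrak f(y),\qquad \psi_*=\psi+\Omega_H\mathfrak f(y)
\end{equation}
the metric is smooth up to the future event horizon $\mu=0$, and the slice $\Sigma_*=\{t_*=0,\ \mu\ge0\}$ is spacelike.

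\subsection{The linearized Einstein equations}
Fix a balanced ring and let $T=\p_t$. From now on all tensors are invariant under the rotations in $\psi$ and $\phi$ and under $\phi\mapsto-\phi$. A \emph{solution} is a smooth solution of $\Ric_g'(h)=0$ on the exterior. It is \emph{localized} if its support meets each slab $|t|\le t_0$ in a compact set. It is \emph{even} or \emph{odd} according to its parity under the isometry $(t,\psi)\mapsto(-t,-\psi)$. Its translate by time $t$ is denoted by $h^t$.

We recall some general facts, see \cite{FH,HW,PW}. Smooth compactly supported data which satisfy the linearized constraints are attained by a localized solution of
\begin{equation}\label{gauged}
\cP h:=\Box h+2\,\mathrm{Rm}(h)=0,\qquad \cD h:=\dv\big(h-\tfrac12(\tr h)g\big)=0,
\end{equation}
supported in the causal future and past of the support of the data. Two solutions with the same data differ by a pure gauge solution. Let $K$ be the second fundamental form and $\Pi=(K-(\tr K)\ga)^\sharp\,dv$. If $h$ is localized, the symplectic product
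$$
W(h,h')=\int_{\{t\}\times\Sigma}\big(\delta\Pi\cdot\delta'\ga-\delta'\Pi\cdot\delta\ga\big)
$$
does not depend on $t$, and it vanishes whenever $h'$ is pure gauge. The \emph{canonical energy}
$$
\cE(h,h')=W(h,\cL_Th')=-W(\cL_Th,h')
$$
is symmetric and invariant under time translation. The number $\cE(h)=\cE(h,h)$ is the second derivative at $s=0$ of the Hamiltonian
\begin{equation}\label{ham}
\int_\Sigma\Big[N\big(|K_s|^2-(\tr K_s)^2-\Scal_{\ga_s}\big)
+2\Omega\,\dv\big(K_s-(\tr K_s)\ga_s\big)(\p_\psi)\Big]dv_s
\end{equation}
along any compactly supported deformation $(\ga_s,K_s)$ tangent to the data of $h$. Here $N$ and $\Omega$ are held fixed. Since the ring is stationary, the first derivative of \eqref{ham} vanishes for every compactly supported deformation.

\subsection{Main results}
Our first result gives growth in a fixed region, in every gauge.

\begin{theorem}[exponential growth for fat rings]\label{t1}
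Consider a balanced ring with $1/2<\nu<1$. There are a localized solution $h$, a compact set $\cK\subset\Sigma$ and constants $c,\si_*>0$ such that
$$
\sup_{\{t\}\times\cK}\big(|h+\cL_\xi g|+|\nabla(h+\cL_\xi g)|\big)\ge c\,e^{\si_*|t|}
$$
for all $t\in\mathbb R$ and all smooth vector fields $\xi$. The norms are taken in any fixed stationary Riemannian metric.
\end{theorem}

The second result shows that the growth comes from a real eigenvalue.

\begin{theorem}[mode instability of fat rings]\label{t2}
Every balanced ring with $1/2<\nu<1$ has a real growing mode which is invariant under both rotations. Its growth rate satisfies $\si\ge\si_*$.
\end{theorem}

\noindent{\bf Remarks:}
\begin{itemize}
\item The argument is not perturbative in $\nu$. The threshold $1/2$ appears as a factor in the explicit formula \eqref{M2}.
\item Both theorems concern the linearized equations, and we do not compute $\si_*$. Our test family gives no instability for thin rings, see Section \ref{sec:thin}.
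\end{itemize}

\subsection{General instability criterion}
The following is a version of the criterion of Prabhu and Wald \cite{PW}. For localized solutions it has a proof without spectral theory.

\begin{theorem}\label{t3}
Assume that
\begin{enumerate}
\item $\cE\ge0$ on odd localized solutions;
\item there is an odd localized solution $h_0$ with $\cE(\cL_Th_0)<0$.
\end{enumerate}
Then $\cE(h_0)>0$. If $\si_*^2=-\cE(\cL_Th_0)/\cE(h_0)$, then
\begin{equation}\label{cosh}
\cE(h_0,h_0^t)\ge\cE(h_0)\cosh(\si_*t)\qquad\text{for all }t.
\end{equation}
\end{theorem}

\begin{proof}
The function $f(t)=\cE(h_0,h_0^t)$ is smooth and even, and $f''(0)=-\cE(\cL_Th_0)>0$. The solution $\frac12(h_0^t+h_0^{-t})$ is odd and localized. The Cauchy--Schwarz inequality for this solution and $h_0$ gives
$$
f(t)^2\le\tfrac12f(0)\big(f(0)+f(2t)\big).
$$
Since $f\not\equiv0$, we have $f(0)>0$. Normalize $f(0)=1$, so that $f(2t)\ge2f(t)^2-1$. For $0<\si<\si_*$, the inequality $f(t)\ge\cosh\si t$ holds for small $t$, and it passes from $t$ to $2t$. Hence it holds for all $t$. Let $\si\to\si_*$.
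\end{proof}

Since $\cE(h_0,h_0^t)=-W(\cL_Th_0,(h_0+\cL_\xi g)^t)$ for every $\xi$, Theorem \ref{t1} follows once conditions (1) and (2) are verified.

In Section \ref{sec:data} we construct initial data with the area and angular momentum of a fat ring and with smaller mass. In Section \ref{sec:prop} we verify condition (1) and study the linearized constraint and the resolvent of $\cP$. In Section \ref{sec:proof} we verify condition (2) and extract the mode. Section \ref{sec:thin} discusses thin rings.

\section{Construction of initial data}\label{sec:data}

Consider any metric of the form $\ga=\ga_2+X_1d\psi^2+X_2d\phi^2$ and any function $\om(x,y)$. Define a vector field $e_\om$ and a tensor $K$ by
$$
e_\om\lrcorner\,dv=d\om\wedge d\psi\wedge d\phi,\qquad K=2\,e_\om^\flat\odot d\psi,
$$
where $\alpha\odot\beta=\frac12(\alpha\otimes\beta+\beta\otimes\alpha)$. Then $\tr K=0$ and $\dv K=0$. The vacuum constraints thus reduce to
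\begin{equation}\label{con}
\Scal_\ga=|K|^2=\frac{2|d\om|^2}{X_1^2X_2}.
\end{equation}
As in Brill's work \cite{Br}, this is a Poisson equation for the conformal factor of $\ga_2$, because
$$
\Scal_\ga=\Scal_{\ga_2}-2\frac{\Delta_{\ga_2}\sqrt{X_1}}{\sqrt{X_1}}-2\frac{\Delta_{\ga_2}\sqrt{X_2}}{\sqrt{X_2}}-\frac{\langle dX_1,dX_2\rangle}{2X_1X_2}.
$$
In particular, \emph{equation \eqref{con} is preserved when $\ga_2$ is replaced by $e^{2u}\ga_2$ with $\Delta_{\ga_2}u=0$}, since both sides are multiplied by $e^{-2u}$.

The data of every ring \eqref{ring}, balanced or not, have this form with
\begin{equation}\label{e}
e_\om=\frac{X_1}{2N}\nabla\Omega .
\end{equation}
It follows that $\p_\tau\om=O(\tau)$ at $B$ and that $\om$ is constant on each axis. We normalize $\om=0$ on $\{x=-1\}$. By the Komar formula, its common value on the other two axes is a fixed multiple of the angular momentum.

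\begin{proposition}\label{p:family}
For every balanced ring $(\ga,\om)$ there is a family $(\ga_s,\om_s)$, defined for small $|s|$ and smooth on $\overline\Sigma$ away from the axes, with $(\ga_0,\om_0)=(\ga,\om)$ and the following properties.
\begin{itemize}
\item[(i)] Away from the axes, it solves \eqref{con} and extends smoothly by reflection in $B$.
\item[(ii)] For $l=0,1,2$,
$$
|\p_s^l(\ga_s-\ga)|\le\frac C{r^2},\quad
|\nabla\p_s^l\ga_s|\le\frac{C}{r^2\dist(\cdot,o)},\quad
|d\p_s^l\om_s|\le\frac{CX_1\sqrt{X_2}}{r^4}.
$$
\item[(iii)] The area of $B$ and the values of $\om_s$ on the axes do not depend on $s$.
\item[(iv)] With $\eta=\sqrt{1-\nu^2}$ and some $\mathsf v\in[0,\frac14]$, the ADM mass $\widetilde M(s)$ satisfies
\begin{equation}\label{M2}
\widetilde M''(0)=-\frac{\pi L\eta^2}{2\nu}(2\nu-1)\Big(4\nu+2\eta-\frac{\eta^2}3\Big)-2\pi L\nu(2\nu-1)^2\,\mathsf v .
\end{equation}
\end{itemize}
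In particular, $\widetilde M''(0)<0$ for $1/2<\nu<1$.
\end{proposition}

\begin{proof}
\emph{Step 1: unbalanced rings.} The mass, the magnitude of the angular momentum and the horizon area of \eqref{ring} are \cite{ER2,EEV}
$$
M=\frac{3\pi R^2\la}{4(1-\nu)},\quad
J=\frac{\pi R^3\sqrt{\la(\la-\nu)(1+\la)}}{2(1-\nu)^2},\quad
A=\frac{8\pi^2R^3\nu^{3/2}\sqrt{\la(1-\la^2)}}{(1-\nu)^2(1+\nu)}.
$$
The Weyl coordinates \cite{Ha}
$$
\rho=N\sqrt{X_1X_2}=\frac{L\sqrt{-G(x)G(y)}}{(x-y)^2},\qquad
z=\frac{L(1-xy)(2+\nu x+\nu y)}{2(x-y)^2}
$$
map the orbit space of $\Sigma^\circ$ conformally onto the half-plane $\rho>0$. On $\rho=0$, the horizon is the interval $|z|\le L\nu/2$ and the disc is $L\nu/2\le z\le L/2$. Their lengths are
$$
\ell_H=L\nu,\qquad \ell_D=L(1-\nu)/2 .
$$
The area element of $B$ is a constant multiple of $dz\,d\psi\,d\phi$, as both are proportional to $(1+\nu x)^{-2}dx\,d\psi\,d\phi$. Differentiation in $R,\la,\nu$ gives the first law with a conical term (compare \cite{HKKR}),
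\begin{equation}\label{law}
dM=\frac\pi2\Big(\ell_H\,d\log A-\ell_D\,db+\frac{R^2(\la-\nu)}{(1-\nu)^2}\,d\log J\Big).
\end{equation}

\emph{Step 2: removing the cone.} Put $Z=z+i\rho$ and
$$
\zeta=\sqrt{\frac{2Z-L\nu}{2Z+L\nu}},\qquad \zeta_0=\sqrt{\frac{1-\nu}{1+\nu}},\qquad
\vartheta=\frac1\pi\arg\frac{\zeta-\zeta_0}{\zeta+\zeta_0}.
$$
The variable $\zeta$ ranges over the first quadrant. The horizon is the imaginary axis and the disc is $[0,\zeta_0]$. Thus $\vartheta$ is harmonic, $0\le\vartheta\le1$, $\vartheta=1$ on $D$, $\vartheta=0$ on the other axes, and $\vartheta$ is even under reflection in $B$. We replace the metric of the ring by
\begin{equation}\label{new}
\widetilde\ga=e^{2b\vartheta}\ga_2+X_1d\psi^2+X_2d\phi^2
\end{equation}
and keep $\om$. The new data solve \eqref{con}, and all their cone angles equal $2\pi$.

At infinity $\zeta=1-L\nu/(2Z)+O(Z^{-2})$, so that
$$
\vartheta=\frac{L\eta}{2\pi}\,\frac{\rho}{|Z|^2}+O\Big(\frac{\rho}{|Z|^3}\Big).
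$$
Let $m$ and $\mathsf v\in[0,\frac14]$ be the mean and the variance of $\vartheta$ over the horizon interval. Comparison with the Poisson formula gives
\begin{equation}\label{m}
\ell_D+m\ell_H=\frac{L\eta}2,\qquad\text{so}\qquad m=\frac{\eta-1+\nu}{2\nu}.
\end{equation}
Since $\rho\sim r_1r_2$ and $|Z|\sim r^2/2$, the leading part of $\widetilde\ga-\ga$ is $2u(dr_1^2+dr_2^2)$ with $u=2bL\eta\,r_1r_2/(\pi r^4)$. Its ADM integrand is $-2\p_ru+4u/r=8u/r$, whose integral over a large sphere is $4\pi^2bL\eta$. The mass and the area of the new data are therefore
\begin{equation}\label{MA}
\widetilde M=M+\frac\pi2\,b(\ell_D+m\ell_H),\qquad
\log\widetilde A=\log A+bm+\frac{b^2}2\mathsf v+O(b^3).
\end{equation}

\emph{Step 3: fixing the area and the angular momentum.} We use $(L,\nu,b)$ as parameters. At $b=0$, the quantities $J^2$ and $A^2$ are constant multiples of $L^3\nu^2(1+\nu)^3/(1-\nu)^3$ and $L^3\nu^4/(1-\nu)^2$. By \eqref{b}, $\p_b\la=-(1-\la^2)$. Hence, at $b=0$,
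\begin{align*}
d\log J^2&=\frac{3\,dL}L+\frac{2(\eta^2+3\nu)}{\nu\eta^2}\,d\nu-\frac{3+8\nu+\nu^2}{2\nu}\,db,\\
d\log\frac{A^2}{J^2}&=\frac{2(1-2\nu)}{\nu\eta^2}\,d\nu+\frac{1+\nu}\nu\,db .
\end{align*}
If $A$ is replaced by $\widetilde A$, the last coefficient becomes $(2\nu+\eta)/\nu$, by \eqref{m} and \eqref{MA}. So the level set of $(J,\widetilde A)$ through the given ring is a smooth curve. We parametrize it by $s$ so that, at $s=0$,
$$
\dot b=2(2\nu-1),\qquad \dot\nu=\eta^2(2\nu+\eta),\qquad
\dot L=-\frac{L\eta}\nu\Big((2\nu+1)\eta+\frac23\eta^2+2\nu\Big).
$$
Along the curve, \eqref{law} and \eqref{MA} give
$$
\widetilde M'(s)=\frac\pi2\,b\,\big(\dot\ell_D+m\dot\ell_H-\ell_H\mathsf v\,\dot b\big)+O(s^2).
$$
At $s=0$,
$$
\dot\ell_D+m\dot\ell_H=\frac\eta2\dot L-\frac{1-\eta}{2\nu}L\dot\nu
=-\frac{L\eta^2}{2\nu}\Big(4\nu+2\eta-\frac{\eta^2}3\Big).
$$
This proves \eqref{M2}.

\emph{Step 4: regularity.} Identify the $(x,y)$ rectangles along the curve, with the corner at infinity removed, by diffeomorphisms which preserve $(r_1,r_2)$ near infinity and are smooth in $(s,x,y)$ up to the boundary. They lift to diffeomorphisms of the slices which extend by reflection in $B$. Let $(\ga_s,\om_s)$ be the pullback of \eqref{new} and $\om$. Properties (i) and (iii) hold by construction, and the last bound in (ii) follows from \eqref{e}.

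For the other bounds, let $d_a$ be the distance to the axes. Near an axis point other than $o$, let $\vartheta_0\in\{0,1\}$ be the value of $\vartheta$ on that axis. Then $\widetilde\ga$ is the sum of the smooth metric $e^{2b\vartheta_0}\ga_2+X_1d\psi^2+X_2d\phi^2$ and the tensor $(e^{2b\vartheta}-e^{2b\vartheta_0})\ga_2$. This tensor is Lipschitz, because $\vartheta$ is Lipschitz, $\vartheta-\vartheta_0=O(d_a)$ and $|\nabla\ga_2|=O(1/d_a)$. The points of $B$ are included, since $\zeta$ or $1/\zeta$ is a regular isothermal coordinate there. Near $o$, the function $\vartheta$ is smooth in polar coordinates on the orbit space. The same argument then applies on dyadic annuli around $o$ after rescaling, and gives the factor $1/\dist(\cdot,o)$. On large dyadic annuli it applies with the additional factor $r^{-2}$. All the ingredients depend smoothly on $s$, so the bounds hold for the $s$-derivatives as well.
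\end{proof}

\section{Properties of the form $\cE$ and the operators $\cC$ and $\cP$}\label{sec:prop}

The results of this section hold for every balanced ring. We fix cutoff functions $0\le\chi_\ep(\tau)\le1$, equal to $1$ for $\tau\le\ep^2$ and to $0$ for $\tau\ge\ep$, with
\begin{equation}\label{cut}
\tau|\chi_\ep'|+\tau^2|\chi_\ep''|\le\frac C{|\log\ep|},\qquad\text{so that}\qquad
\int\tau\big(|\chi_\ep'|+\tau|\chi_\ep''|\big)^2d\tau\to0 .
\end{equation}
By $\dot H^1$ we denote the tensors on $\Sigma$ with $\int(|\nabla u|^2+r^{-2}|u|^2)<\infty$. No condition is imposed on $B$.

\subsection{The energy of odd solutions}
The next statement is due to Prabhu and Wald \cite{PW}. We include a proof in our setting.

\begin{proposition}\label{p:odd}
$\cE(h)\ge0$ for every odd localized solution $h$.
\end{proposition}

\begin{proof}
Under $\psi\mapsto-\psi$, the tensor $\delta\ga$ is odd and $\delta K$ is even. Hence $\delta\ga=2X_1d\psi\odot\beta$ with $\beta=\beta_xdx+\beta_ydy$. The form $\beta$ is smooth on $\Sigma$, because a smooth rotation invariant tensor of this parity is divisible by $x^1dx^2-x^2dx^1$ in Cartesian coordinates at the axis. Let $I_s=\mathrm{Id}+s\,\p_\psi\otimes\beta$ and $p=\delta K-2\beta\odot e_\om^\flat$, and use in \eqref{ham} the deformation
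$$
\ga_s=\ga(I_s\cdot,I_s\cdot),\qquad K_s=(K+sp)(I_s\cdot,I_s\cdot).
$$
The volume form does not change. By parity, $|K_s|^2=|K|^2+s^2|p|^2$, and $\tr K_s=s\tr p$. The Kaluza--Klein formula gives $\Scal_{\ga_s}=\Scal_\ga-\frac{s^2}4X_1(d\beta)_{ij}(d\beta)^{ij}$. The second term in \eqref{ham} vanishes: it involves the divergence of $e_\om$ plus an invariant multiple of $\p_\psi$. Therefore
\begin{equation}\label{low}
\cE(h)\ge-2\int_\Sigma N(\tr p)^2 .
\end{equation}

A normal displacement of $\Sigma$ by $\alpha\in C_c^\infty(\Sigma)$ is an odd gauge transformation. It preserves $\cE(h)$ and adds $(\Delta-|K|^2)\alpha$ to $\tr p$. By the Lax--Milgram lemma there is $\alpha\in\dot H^1$ with $\alpha|_B=0$ and $(\Delta-|K|^2)\alpha=-\tr p$. It is smooth up to $B$, so $\alpha=O(\tau)$. Multiply $\alpha$ by $1-\chi_\ep$ and by a standard cutoff at $r\sim1/\ep$. The commutators with $\Delta$ tend to zero in $L^2(N\,dv)$, near $B$ by \eqref{cut} and near infinity because $\alpha\in\dot H^1$. So the right side of \eqref{low} can be made arbitrarily small.
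\end{proof}

\subsection{The linearized constraint}\label{sec:con}
Here and in Section \ref{sec:neg}, tensors on $\Sigma$ are also invariant under $\psi\mapsto-\psi$. We write $U=(q,w)$ for a variation of $(\ga,\om)$, and put
$$
\|U\|^2=\int_\Sigma\Big(|\nabla q|^2+\frac{|q|^2}{r^2}+\frac{|dw|^2}{X_1^2X_2}\Big).
$$
Let $\cH$ be the completion of the pairs which are smooth on $\overline\Sigma$ and vanish near the axes and near infinity. Let $\cH_0\subset\cH$ be the closure of $C_c^\infty(\Sigma^\circ)$. The axes have codimension two, hence zero capacity. So $(q,0)\in\cH$ for every $q\in\dot H^1$, and $(q,0)\in\cH_0$ if in addition $q$ vanishes on $B$.

The linearization of \eqref{con} is
$$
\cC U=\dv(\dv q-d\tr q)+\langle V,q\rangle-\frac{4\langle d\om,dw\rangle}{X_1^2X_2},
$$
where $V$ is smooth on $\Sigma^\circ$ and $|V|\le Cr^{-4}$. We have the identity
\begin{equation}\label{div}
N\,\cC U=\dv\big(N(\dv q-d\tr q)-q(\nabla N)+(\tr q)\nabla N-2\Omega\,e_w\big).
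\end{equation}
Indeed, the terms in $w$ agree by \eqref{e}. The difference of the terms in $q$ contains no derivatives of $q$. It integrates to zero for all compactly supported $q$, since the ring is a critical point of \eqref{ham}, and so it vanishes.

The weak form of $\cC$,
$$
\cC(U,u)=\int_\Sigma\Big[\langle du,d\tr q-\dv q\rangle+u\langle V,q\rangle-\frac{4u\langle d\om,dw\rangle}{X_1^2X_2}\Big],
$$
is bounded on $\cH\times\dot H^1$. Let $\|\cC U\|_*$ be the norm of $\cC(U,\cdot)$ on $\dot H^1$, and let
$$
\cS=\{U\in C_c^\infty(\Sigma^\circ):\cC U=0\}.
$$
The elements of $\cS$ are the data of even localized solutions. As in Corvino's gluing method \cite{Cor}, there are many of them because $\cC^*$ is overdetermined. The duality argument below is modelled on the classical one for divergence free vector fields \cite{AG}.

\begin{proposition}\label{p:dense}
There is $C$ such that $\dist_{\cH}(U,\cS)\le C\|\cC U\|_*$ for all $U\in\cH_0$.
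\end{proposition}

\begin{proof}
We use Ne\v cas' inequalities \cite{AG}. On a bounded connected Lipschitz domain, for every integer $k$,
\begin{equation}\label{necas}
\|f\|_{H^k}\le C\big(\|\p f\|_{H^{k-1}}+\|f\|_{H^{k-1}}\big),\qquad
\|f-\bar f\|_{L^2}\le C\|\p f\|_{H^{-1}},
\end{equation}
where $\bar f$ is the mean. If $H^1_0$ carries the gradient norm, the second constant is invariant under dilations. Functionals on invariant tensors are extended to all tensors by averaging.

\emph{Step 1: the kernel of $\cC^*$.} The $q$-component of $\cC^*u$ is $\nabla^2u-(\Delta u)\ga+uV$, and it determines $\nabla^2u$ up to a term of order zero. By \eqref{div}, $\cC^*N=0$. So for $u=Nv$ this component equals
\begin{equation}\label{adj}
S-(\tr S)\ga,\qquad S=N\nabla^2v+2\,dN\odot dv .
\end{equation}
If it vanishes, then $v$ is smooth and $S=0$. The $\psi\psi$ and $\phi\phi$ components give $\langle dv,dX_1\rangle=\langle dv,dX_2\rangle=0$. The form $dX_1\wedge dX_2$ is analytic and does not vanish identically near infinity. Hence, on any connected invariant open subset of $\Sigma^\circ$, the kernel of $\cC^*$ is spanned by $N$.

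\emph{Step 2: interior solvability.} Let $O\subset\Sigma^\circ$ be connected, open and invariant. For $k\ge2$, let $\cS^k(O)$ be the space of $H^k$ solutions of $\cC U=0$ with compact support in $O$. Suppose that $\Lambda\in H^{-k}_{loc}(O)$ annihilates $\cS^k(O)$. On a smooth connected invariant domain $O'\Subset O$, the operator $\cC^*:H^{2-k}\to H^{-k}$ has closed range, by \eqref{necas} and Rellich's theorem. This range is the annihilator of the kernel of $\cC$ on $H_0^k(O')$. So $\Lambda=\cC^*u$ on $O'$. By Step 1 these solutions can be normalized to agree, and
\begin{equation}\label{Lam}
\Lambda=\cC^*u\quad\text{on }O .
\end{equation}
By elliptic regularity, $\Lambda\in H^{-l}_{loc}$ implies $u\in H^{2-l}_{loc}$.

In particular, a functional in $H^{-k}(O)$ which annihilates $\cS^{k+1}(O)$ also annihilates $\cS^k(O)$. So $\cS^{k+1}(O)$ is dense in $\cS^k(O)$ in the $H^k$ norm. For $O\Subset\Sigma^\circ$ we apply this successively for $k=2,3,\dots$ with summable errors. The limit is smooth and supported in $\overline O$. Thus $\cS$ is dense in $\cS^2(\Sigma^\circ)$ in the norm of $\cH$.

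\emph{Step 3: behaviour at the axes, at $B$ and at infinity.} Let $\Lambda\in\cH_0^*$ annihilate $\cS$. By Step 2, \eqref{Lam} holds on $\Sigma^\circ$ with $u\in H^1_{loc}(\Sigma^\circ)$. We claim that $u-cN\in\dot H^1$ for some constant $c$.

In a suitable chart, the part of $\Sigma^\circ$ in a ball of small radius $\ep$ around a point of $\overline\Sigma$ is a finite union of balls, half-balls or quarter-balls. Let $O$ be one of these convex sets. Let $O_\theta\Subset O$, $\frac12\le\theta<1$, be its dilates about an interior point. Apply the second inequality in \eqref{necas} to $\p u$, and Poincar\'e's inequality to $u$. Since $\|f\|_{H^{-1}}\le C\ep\|f\|_{L^2}$ on $O_\theta$, we get
$$
\|u\|_{H^1(O_\theta)}\le C\|\Lambda\|+C\ep\|u\|_{H^1(O_\theta)}+C\|u\|_{H^1(O_{1/2})},
$$
with $C$ independent of $\theta$ and $\ep$. For small $\ep$ this gives $u\in H^1(O)$. Sets of codimension two are removable for $H^1$, so $u\in H^1_{loc}(\overline\Sigma)$. By density of test tensors vanishing near the axes, the $q$-component of \eqref{Lam} now holds on all of $\Sigma$.

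Near infinity put $v=u/N$, and let $E_j=\{2^j<r<2^{j+1}\}$. By rotational invariance, the Cartesian derivatives of $v$ have mean zero on $E_j$. So \eqref{adj} and \eqref{necas} give
$$
\|\p v\|_{L^2(E_j)}\le C\|\Lambda\|_{H^{-1}(E_j)}+C4^{-j}\|\p v\|_{L^2(E_j)},
$$
where only the $q$-component of $\Lambda$ enters. The annuli are disjoint, so the first terms on the right are square summable. Hence $\p v\in L^2$ near infinity. By Hardy's inequality, $(v-c)/r\in L^2$ there for some $c$. This proves the claim.

\emph{Step 4: conclusion.} Replace $u$ by $u-cN$. By density, $\Lambda=\cC(\cdot,u)$ on $\cH_0$. The function $u\in\dot H^1$ is unique, since $N\notin\dot H^1$. By the closed graph theorem, $\|u\|_{\dot H^1}\le C\|\Lambda\|$. Thus $|\Lambda(U)|\le C\|\Lambda\|\,\|\cC U\|_*$ for every $\Lambda$ annihilating $\cS$, and the Hahn--Banach theorem finishes the proof.
\end{proof}

\subsection{The resolvent of $\cP$}
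Let $\cP_\si=e^{-\si t_*}\cP e^{\si t_*}$, acting on stationary tensors, which we regard as sections over $\Sigma_*$. Let $\|\cdot\|_n$ be the norm of the ordinary Sobolev space $H^n(\Sigma_*)$, with $\mu$ as the boundary coordinate. Let $\mathcal X^n$ be the closure of $H^{n+1}$ in the norm $\|u\|_n+\|\cP_0u\|_{n-1}$. Since $\cP_\si-\cP_0$ has order one, $\cP_\si:\mathcal X^n\to H^{n-1}$ is a holomorphic family. The next proof uses the red-shift method of \cite{DR,Wa}; see also \cite{Va}.

\begin{proposition}\label{p:res}
For all large $n$, the operator $\cP_\si:\mathcal X^n\to H^{n-1}$ is invertible when $\operatorname{Re}\si$ is large, and its inverse is meromorphic in $\operatorname{Re}\si>0$.
\end{proposition}

\begin{proof}
By \eqref{tstar}, the principal symbol of $\cP_\si$ is scalar. It differs from $\ga^{-1}$, written with $\psi_*$ in place of $\psi$, by the symmetric product of $\p_{\psi_*}$ with a smooth vector field. On invariant tensors, $\nabla_{\p_{\psi_*}}$ has order zero. So on these tensors $\cP_\si$ agrees with an operator which is elliptic for $\mu>0$. In a collar of the boundary, after trivializing the bundle and dividing by a positive function, this operator is
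$$
P=\mu\p_\mu^2+\Delta_\mu+(a_0+\si a_1)\p_\mu+P_1 .
$$
Here $\Delta_\mu$ is the Laplacian of a smooth family of metrics on $S^1\times S^2$, and $P_1$ is a tangential operator of order one. The matrix $a_0$ does not depend on $\si$, and $a_1=2\mu\mathfrak f'\ge0$.

Let $u$ be smooth and supported in the collar, and let $\nabla'$ be the tangential gradient. For each derivative $\p^\alpha$ of order at most $n-1$, pair $\p^\alpha Pu$ with $\p^\alpha u$ and integrate the second order terms by parts. There is no boundary term, and we get
$$
\|\nabla'u\|_{n-1}^2\le C\big(\|Pu\|_{n-1}+\|u\|_n\big)\|u\|_{n-1}.
$$
Next put $v=\p_\mu^{n-1}u$, pair $\p_\mu^{n-1}Pu$ with $\p_\mu v$, and take real parts. The terms $\mu\p_\mu^2v+(n-1)\p_\mu v$ contribute $(n-\frac32)\|\p_\mu v\|_0^2$. The boundary term coming from $\Delta_\mu v$ is $\frac12\int_{\mu=0}|\nabla'v|^2\ge0$. Hence, for $\operatorname{Re}\si>0$,
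$$
\big(n-\tfrac32-\sup|a_0|\big)\|\p_\mu^nu\|_0^2\le C\big(\|Pu\|_{n-1}+\|\nabla'u\|_{n-1}+\|u\|_{n-1}\big)\|u\|_n .
$$
For $n>\frac32+\sup|a_0|$, these two inequalities and interpolation give $\|u\|_n\le C(\|Pu\|_{n-1}+\|u\|_0)$.

At infinity the coefficients of $\cP_\si$ converge, with all derivatives, to those of $\Delta_{\mathbb R^4}-\si^2$, which is invertible for $\operatorname{Re}\si>0$. Together with interior elliptic estimates, this gives
$$
\|u\|_n\le C_\si\big(\|\cP_\si u\|_{n-1}+\|u\|_{L^2(r\le C_\si)}\big),\qquad u\in\mathcal X^n .
$$
So $\cP_\si$ has closed range and finite dimensional kernel for $\operatorname{Re}\si>0$.

The slices $t_*=\mathrm{const}$ are spacelike, and the horizon is an outflow boundary. By the usual energy estimates and stationarity, the $H^k$ norms of solutions of $\cP h=0$ grow at most like $e^{C_kt_*}$. So $\cP_\si$ is injective for large $\operatorname{Re}\si$. It also has dense range there, as one sees by taking the Laplace transform of solutions with $h=0$ and arbitrary smooth compactly supported $\p_{t_*}h$ on $\Sigma_*$. It is therefore invertible. By continuity of the index, $\cP_\si$ is Fredholm of index zero in the whole half-plane, and the analytic Fredholm theorem applies.
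\end{proof}

\section{Proof of Theorems \ref{t1} and \ref{t2}}\label{sec:proof}

We now fix a balanced ring with $1/2<\nu<1$.

\subsection{Compactly supported data of negative energy}\label{sec:neg}

\begin{proposition}\label{p:neg}
There is $U\in\cS$ whose solution has negative canonical energy.
\end{proposition}

\begin{proof}
\emph{Step 1: the energy as a form on $\cH$.} Given data $(\hat\ga,\hat\om)$, let $\Gamma$ be the difference of the connections of $\hat\ga$ and $\ga$, and let $Y^k=\hat\ga^{ij}\Gamma^k_{ij}-\hat\ga^{ik}\Gamma^j_{ij}$. With $\Ric$ the Ricci tensor of $\ga$, put
$$
\cF=\int_\Sigma\Big\{N\big(|\hat K|^2-\hat\ga^{ij}(\Ric_{ij}+\Gamma^k_{il}\Gamma^l_{jk}-\Gamma^k_{ij}\Gamma^l_{kl})\big)+Y(N)\Big\}dv_{\hat\ga}-2\varkappa\,|B|_{\hat\ga}.
$$
The expression in braces equals
\begin{equation}\label{braces}
N\big(|\hat K|^2-\Scal_{\hat\ga}\big)+\dv_{\hat\ga}(NY).
\end{equation}
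Let $\cF'(U)$ and $\cQ(U)$ be obtained by differentiating once and twice under the integral sign along $(\ga+sq,\om+sw)$. Along this line $Y^k=s\,\hat\ga^{kl}\hat\ga^{ij}(\nabla_iq_{jl}-\nabla_lq_{ij})$, and we find
\begin{equation}\label{Q}
\begin{split}
\cQ(U)={}&\int_\Sigma\Big[N\,Q_1+\big\langle(\tr q)\nabla N-2q(\nabla N),\dv q-d\tr q\big\rangle\\
&\qquad-2q^{ij}\nabla_iq_{jl}\nabla^lN+\langle\nabla N,\nabla|q|^2\rangle\Big]
+\varkappa\int_B\Big(|q_B|^2-\frac12(\tr q_B)^2\Big).
\end{split}
\end{equation}
Here $q_B$ is the pullback of $q$ to $B$, and $Q_1$ is a quadratic form with bounded coefficients in $\nabla q$, $q/r$ and $dw/(X_1\sqrt{X_2})$. Both $\cF'$ and $\cQ$ are continuous on $\cH$. By \eqref{ham} and \eqref{braces}, $\cQ=\cE$ on $\cS$.

If $U$ is smooth and vanishes near the axes and near infinity, then \eqref{div} gives
$$
\cF'(U)=\int_B\big(\varkappa\tr q_B-2\Omega_H\langle e_w,\p_\tau\rangle\big)-\varkappa\int_B\tr q_B=0,
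$$
because the flux of $e_w$ is proportional to the difference of the values of $w$ on the axes. So $\cF'=0$ on $\cH$.

\emph{Step 2: the explicit direction.} Let $U_*=(q,w)$ be the tangent at $s=0$ to the family in Proposition \ref{p:family}. By (ii), $q\in\dot H^1$. By (iii), $w$ vanishes on the axes, so (ii) gives $|w|\le Cd_aX_1\sqrt{X_2}\,r^{-4}$, where $d_a$ is the distance to the axes. Cutting $w$ off near the axes and near infinity therefore shows that $U_*\in\cH$. For the same reasons, the second derivative of the family lies in $\cH$.

Evaluate $\cF$ on the family by means of \eqref{braces}. The first term vanishes by (i). The flux of $NY$ vanishes on $B$, and by (ii) its flux through shrinking tubes around the axes tends to zero. The flux at infinity is $16\pi(\widetilde M(s)-\widetilde M(0))$, and the area is constant. The bounds (ii) allow us to differentiate twice under the integral sign. Since $\cF'=0$, we obtain
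\begin{equation}\label{star}
\cQ(U_*)=16\pi\widetilde M''(0)<0,\qquad \cC(U_*,\cdot)=0 .
\end{equation}
For the second identity, it suffices to test with smooth functions vanishing near the axes and near infinity. We have $\cC U_*=0$ on $\Sigma^\circ$, and $(\dv q-d\tr q)(\p_\tau)=0$ on $B$ by reflection symmetry.

\emph{Step 3: a gauge at $B$.} Let $\xi$ be a smooth invariant vector field with bounded support which extends smoothly by reflection in $B$. Pulling back $(\ga_s,\om_s)$ by the time $s$ flow of $\xi$ preserves properties (i)--(iv). So \eqref{star} also holds for
$$
U_*+(\cL_\xi\ga,\xi\om).
$$
The added term depends continuously in $\cH$ on $\xi\in H^2$, because $|d(\xi\om)|\le CX_1\sqrt{X_2}(|\xi|+|\nabla\xi|)$ by the smoothness of $K$. Hence \eqref{star} persists when the reflected field is only of class $H^2$.

We choose $\xi=\xi^\tau\p_\tau+\xi_B$ near $B$, in Gaussian coordinates. On $B$ the tensor $q$ is Lipschitz, and its mixed components vanish by reflection symmetry. Since the area is constant,
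$$
\int_B\tr q_B=0 .
$$
So there is a gradient field $\xi_B\in H^2(B)$ with $2\dv_B\xi_B=-\tr q_B$. By the trace theorem there is $\xi^\tau\in H^2$ with $\xi^\tau=0$ and $2\p_\tau\xi^\tau=-q_{\tau\tau}$ on $B$, and its odd extension is in $H^2$. After this change, which we make without changing notation, \eqref{star} holds and the boundary value $q|_B$ is tangential, trace free and in $H^1(B)$.

\emph{Step 4: cutting off at $B$.} Consider the subspace of $\cH$ on which $q|_B$ is tangential and trace free. It contains $\cH_0$ and $U_*$. On it, the identity
$$
\int_\Sigma\langle\nabla N,\nabla|q|^2\rangle=-\varkappa\int_B|q|^2-\int_\Sigma(\Delta N)|q|^2
$$
cancels the boundary integral in \eqref{Q}. So on this subspace $\cQ$ is continuous with respect to the weaker norm
$$
|U|_0^2=\int_\Sigma\Big[N|\nabla q|^2+\frac{N|dw|^2}{X_1^2X_2}+\frac{|q|^2}{r^2}+|\dv q-d\tr q|^2+|\nabla_iq_{jl}\nabla^lN|^2\Big].
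$$
Let $q_1$ be the extension of $q|_B$ to a collar by parallel transport along normal geodesics. It belongs to $H^1$, and $\tr q_1=0$, $q_1(\p_\tau)=0$. Therefore
$$
\dv(\chi_\ep q_1)=\chi_\ep\dv q_1,\qquad |q_1(\nabla N)|\le C\tau|q_1| .
$$
Let $w_1$ be a smooth approximation of $w$ in $\cH$ which vanishes near the axes and near infinity. Put $U_\ep=\chi_\ep\cdot(q_1,w_1)$. The two relations above and \eqref{cut} give $|U_\ep|_0\to0$. Together with $\p_\tau\om=O(\tau)$, they also give $\|\cC U_\ep\|_*\to0$.

The pair $(q,w_1)-U_\ep$ lies in $\cH_0$. Choosing first $w_1$ and then $\ep$, we obtain $U^j\in\cH_0$ with $|U^j-U_*|_0\to0$ and $\|\cC U^j\|_*\to0$. By Proposition \ref{p:dense} there are $\widehat U^j\in\cS$ with $\|\widehat U^j-U^j\|\to0$. Then $|\widehat U^j-U_*|_0\to0$, and so $\cQ(\widehat U^j)\to\cQ(U_*)<0$.
\end{proof}

\subsection{Integration in time and proof of Theorem \ref{t1}}

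\begin{proposition}\label{p:prim}
Every $U\in\cS$ is the Cauchy datum of $\cL_Th_0$ for some odd localized solution $h_0$.
\end{proposition}

\begin{proof}
Let $h$ be a solution of \eqref{gauged} with datum $U$, supported in the causal future and past of $\operatorname{supp}U$. Taking its even part, we may assume that it is even. Integrate its components in time,
$$
h_1(t,\cdot)=\int_0^th(t',\cdot)\,dt' .
$$
This tensor is odd and localized, and $\cL_Th_1=h$. The error $S=\Ric'_g(h_1)$ is odd and stationary. Evaluating it at $t=0$, we see that it is supported in $\mathbb R\times\operatorname{supp}U$. By parity, its only nonzero components are $S_{Ia}$ with $I\in\{t,\psi\}$ and $a\in\{x,y\}$. In particular it is trace free, and so it is divergence free by the linearized Bianchi identity.

Since $\p_I$ is a Killing field, the one-form $S_I=S_{Ia}dx^a$ is divergence free. If $*$ is the Hodge operator of $\ga_2$, this says that $d(\rho*S_I)=0$ on the half-plane $\rho>0$. A closed compactly supported one-form on the half-plane has a compactly supported primitive. Thus $\rho*S_I=d\Theta_I$ with $\Theta_I\in C_c^\infty$.

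We remove $S$ by a stationary odd correction
$$
h_2=2\sum_I(\p_I)^\flat\odot\beta^I,
$$
where $\beta^t,\beta^\psi$ are one-forms on the half-plane. It is the variation of $g$ under $dx^I\mapsto dx^I+s\beta^I$. By parity, $\Ric'_g(h_2)$ has only components $Ia$. The identity $\nabla^\alpha(d\xi^\flat)_{\alpha\beta}=-2\Ric_{\alpha\beta}\xi^\alpha$ for the Killing fields $\xi=\p_I$ of the varied metric gives
$$
\Ric'_g(h_2)_{Ia}=-\frac1{2\rho}\nabla^c\big(\rho\,g_{IJ}(d\beta^J)_{ca}\big),
$$
where $\nabla$ is now the connection of $\ga_2$. So $h_1+h_2$ is a solution provided that
$$
\rho\,g_{IJ}*d\beta^J=\pm2\Theta_I,
$$
with a fixed sign. Since $\det(g_{IJ})=-N^2X_1\ne0$, this prescribes $d\beta^J$ as a smooth compactly supported two-form on the half-plane.

Such a form has a compactly supported primitive if its integral is zero. To arrange this, subtract a multiple of $d\big(\chi_1(\rho)\chi_2(z)\,dz\big)$. Here $\chi_1$ is smooth, equals $1$ near $0$ and has bounded support, and $\chi_2\in C_c^\infty(L/2,\infty)$ has integral one. The one-form $\chi_1\chi_2\,dz$ is smooth on $\Sigma$, because $z$ is. Its support meets the axis $y=-1$ but is compact in $\Sigma$. Hence $h_2$ is smooth and localized, and $h_0=h_1+h_2$ has the required properties.
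\end{proof}

Propositions \ref{p:neg} and \ref{p:prim} give condition (2) of Theorem \ref{t3}, and Proposition \ref{p:odd} is condition (1). This proves Theorem \ref{t1}.

\subsection{Proof of Theorem \ref{t2}}
Let $h_0$ be the solution just constructed, and let $h$ be a localized solution of \eqref{gauged} with the same data. Solving $\cP h=0$ in the extension through the bifurcate horizon, we see that $h$ is smooth up to the future event horizon. Its support in $\Sigma_*$ is bounded. For large $\operatorname{Re}\si$, the Laplace transform $\hat h(\si)=\int_0^\infty e^{-\si t_*}h\,dt_*$ satisfies
$$
\cP_\si\hat h=f_0+\si f_1,\qquad e^{-\si t_*}\cD(e^{\si t_*}\hat h)=f_2,
$$
where the $f_i$ are smooth and have bounded support. By Proposition \ref{p:res}, $\hat h$ continues meromorphically to $\operatorname{Re}\si>0$ with values in every $H^n$, and both equations persist.

Put $f(t)=\cE(h_0,h_0^t)=-W(\cL_Th_0,h^t)$. On the slice $t=0$, the expression $W(\cL_Th_0,\cdot)$ is a compactly supported distribution. Hence, up to an entire function, the Laplace transform of $f$ is
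$$
-W\big(\cL_Th_0,e^{\si t_*}\hat h(\si)\big).
$$
By \eqref{cosh} and the energy estimates, $f$ is positive and its abscissa of convergence $\si_0$ lies in $[\si_*,\infty)$. By Landau's theorem, the Laplace transform of a positive function is singular at the real point of its abscissa of convergence \cite[Chapter II]{Wi}. So $e^{\si t_*}\hat h(\si)$ has a pole at $\si_0$. Write its principal part as $\sum_{j=1}^k(\si-\si_0)^{-j}v_j$. The $v_j$ are real, they solve \eqref{gauged}, and
$$
(\cL_T-\si_0)v_j=v_{j+1},\qquad v_{k+1}=0 .
$$
Each $v_j$ is $e^{\si_0t_*}$ times a polynomial in $t_*$ whose coefficients lie in every $H^n$. At least one of them has $W(\cL_Th_0,v_j)\ne0$, and so is not pure gauge.

The coefficients decay exponentially, by the usual Agmon argument. Indeed, by descending induction on the power of $t_*$, each coefficient $u$ solves, for large $r$, an equation $(\Delta_{\mathbb R^4}-\si_0^2+E)u=f_3$. Here $f_3$ decays exponentially, and $E$ is a second order operator whose coefficients tend to zero with all their derivatives. Multiply by $\chi^2e^{2\ep\min(r,2l-r)}u$, where $\chi$ is a cutoff near infinity and $\ep$ is small. Integrating by parts and letting $l\to\infty$, we get $e^{\ep r}u\in L^2$. Elliptic estimates give the decay of all derivatives. This argument needs only polynomial bounds on $u$.

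Let $j$ be the largest index for which $v_j$ is not pure gauge. If $j=k$, then $v_k$ is a growing mode. Otherwise $v_{j+1}=\cL_\xi g$, and by averaging we may take $\xi$ invariant. The invariant fields $\xi$ with $\cL_\xi g\in\operatorname{span}(v_{j+1},\dots,v_k)$ form a finite dimensional space preserved by $\cL_T$. Projecting onto the generalized eigenspace of $\si_0$, we may assume that $\xi=e^{\si_0t_*}\sum_it_*^i\xi_i$ with stationary $\xi_i$.

The identity $\nabla^2\xi=\mathrm{Rm}*\xi+\nabla v_{j+1}$, written schematically, is a linear ordinary differential equation for $(\xi,\nabla\xi)$ along curves. It shows that $\xi$ extends smoothly to the horizon. Since $\mathrm{Rm}=O(r^{-4})$, it also shows that $\xi$ grows at most polynomially in $r$. Moreover $\Box\xi=\cD v_{j+1}=0$, so the $\xi_i$ decay exponentially by the preceding argument. Put
$$
\xi'=e^{\si_0t_*}\sum_i\frac{t_*^{i+1}}{i+1}\,\xi_i .
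$$
Then $v_j-\cL_{\xi'}g$ is annihilated by $\cL_T-\si_0$, and it is the required growing mode. \qed

\section{Thin rings}\label{sec:thin}

Fatness was used only for the sign of \eqref{M2}. At $\nu=1/2$ this expression vanishes. For $0<\nu<1/2$ we have
$$
\frac{\eta^2}{2\nu}\Big(4\nu+2\eta-\frac{\eta^2}3\Big)>2\eta^2>\frac32>2\nu(1-2\nu)\,\mathsf v ,
$$
so $\widetilde M''(0)>0$. Our family therefore detects an instability exactly on the fat branch. This agrees with \cite{EEV,FMR}, where no rotationally symmetric instability of thin rings was found. The instabilities of thin rings observed numerically in \cite{SaW,FKT} break the symmetry in $\psi$.

Positivity in one direction does not prove stability. We do not know whether $\cE\ge0$ on all invariant localized solutions when $\nu<1/2$.

\end{document}
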